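# Representations of highly connected matroids: Kahn's conjecture and confinement to a subfield

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, over every finite field, sufficiently vertically connected matroids have a bounded number of inequivalent representations. We also prove that a highly connected represented matroid with a large projective geometry minor and no large balanced uniform minor is a bounded-rank perturbation of a matroid confined to a finite subfield. The second result holds over every field. Both proofs compare two representations using linear matroid parity, and neither uses the matroid minors structure theorem.

## 1. Introduction

We follow Oxley [15]. A matroid on $E$ is *vertically $k$-connected* if, whenever $\lambda(S)<k-1$, one of $S$ and $E-S$ is spanning. Every $k$-connected matroid has this property. Two representations are *equivalent* if they differ by row operations and column scaling.

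### Inequivalent representations

Kahn [10] conjectured that, over each finite field, 3-connected matroids have boundedly many inequivalent representations. He proved this for $\mathrm{GF}(4)$. Oxley, Vertigan and Whittle [16] proved it for $\mathrm{GF}(5)$ and disproved it for all larger fields. Geelen and Whittle [8] recovered it for 4-connected matroids over *prime* fields.

For non-prime fields, Geelen, Gerards and Whittle [4] showed that no level of vertical connectivity independent of the field suffices. This leaves the question of whether a level depending on the field suffices. I know of no published proof for any non-prime field with more than four elements.

**Theorem 1.** *For every finite field $F$ there are integers $k$ and $c$ such that every vertically $k$-connected matroid has at most $c$ inequivalent representations over $F$.*

### Confinement to a subfield

For subspaces of a vector space, put
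$$\operatorname{dist}(U,U')=\dim(U+U')-\dim(U\cap U').$$
An $F$-matrix is *$t$-close* to a subfield $F_0$ if, after column scaling, its row space is within distance $t$ of the row space of an $F_0$-matrix. It is then a rank-$(\le t)$ perturbation of a represented matroid confined to $F_0$, in the sense of [5].

**Theorem 2.** *For all $s,m\ge2$ and every prime power $q$ there are integers $k,n,t$ with the following property. Let $A$ represent a vertically $k$-connected matroid $M$ over an arbitrary field. Suppose that $M$ has a $\mathrm{PG}(n-1,q)$-minor, no $U_{s,2s}$-minor, and no $\mathrm{PG}(m-1,q')$-minor with $q'>q$. Then $A$ is $t$-close to $\mathrm{GF}(q)$.*

**Corollary 3.**

1. *For each $s\ge2$ there are $k,n,t$ such that the following holds over every field. If a vertically $k$-connected matroid has a rank-$n$ projective geometry minor and no $U_{s,2s}$-minor, then each of its representations is $t$-close to a finite subfield over which $U_{s,2s}$ is not representable.*
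2. *For each finite field $F$ of characteristic $p$ and each $m$ there are $k,n,t$ such that the following holds. If a vertically $k$-connected matroid has a $\mathrm{PG}(n-1,p)$-minor and no $\mathrm{PG}(m-1,F)$-minor, then each of its $F$-representations is $t$-close to a proper subfield.*

Part 1 settles Conjecture 9.1 of Geelen, Gerards and Whittle [5] for representable matroids with a large projective geometry minor. Part 2 is their Theorem 3.4, announced in 2013. To my knowledge no proof of it has appeared, and the companion Theorem 3.1 of [5] proved false as stated [9].

The best earlier results with proofs need stronger hypotheses.

- Geelen and Nelson [7] treat abstract matroids with a *spanning* projective geometry.
- Geelen and Kapadia [6] treat 3-connected representable matroids with a large $\mathrm{PG}(n-1,q)$-minor and no $U_{2,q^2+1}$-minor.
- Nelson and van Zwam [14] treat round $\mathrm{GF}(q)$-regular matroids with such a minor.

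We do not treat the frame-matroid case of [5], or non-representable matroids.

### Method

We build on the main idea of Nelson and van Zwam [14]. They replace a $\mathrm{GF}(q^2)$-matrix $A+\omega B$ by $\binom AB$, which amounts to stacking it on its Galois conjugate. They work one element at a time, so that the excess rank stays bounded. They then use a tangle, by a technique they credit to Geelen, Gerards and Whittle, to carry this excess to a minor in which the geometry is a restriction.

We do this for an arbitrary pair of representations. The new difficulty is that contraction preserves roundness but not vertical $k$-connectivity. We therefore measure the excess by a matroid parity problem, which needs no connectivity. This use of parity is modelled on its use for packing paths in group-labelled graphs [17].

## 2. Preliminaries

We view a representation $A$ of a rank-$r$ matroid $M$ as a spanning family $(a_e)_{e\in E}$ in a space $V$. We write $V_S$ for the span of $S\subseteq E$, and $U(A)\le F^E$ for the row space. A *cycle* is a vector $x$ with $Ax=\sum x_ea_e=0$.

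For $D\in(F^\times)^E$, put $AD=(D_ea_e)$. We write $\operatorname{dist}(A,A')$ for the distance between the row spaces. Distance does not increase on intersecting with a fixed subspace or applying a linear map, so it does not increase on taking minors.

We use the following results.

**(R1) Tutte's linking theorem** [15, §8.5]. For disjoint $Z_1,Z_2\subseteq E$ there is an independent set $C\subseteq E-(Z_1\cup Z_2)$, skew to each $Z_i$, such that in $M/C$ the spans of $Z_1$ and $Z_2$ meet in dimension $\min\{\lambda(S):Z_1\subseteq S\subseteq E-Z_2\}$.

**(R2) Lovász's parity theorem** [12]. Consider a finite family of subspaces of dimension at most 2, over any field. The largest size of an independent subfamily of 2-dimensional members equals
$$\min\Big(\dim X+\sum_B\big\lfloor \tfrac12\dim\big((\langle B\rangle+X)/X\big)\big\rfloor\Big).$$
The minimum is over subspaces $X$ and partitions of the family into blocks $B$.

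**(R3)** [1]. For each finite $F$ and each $n$, every cosimple $F$-representable matroid of sufficiently large finite girth has $M(K_n)$ or $M(K_n)^*$ as a minor.

**(R4)** [13], as stated in [7, Theorem 2.3]. There is an integer $\eta=\eta(s,m,q)\ge0$ with the following property. If $M$ has no $U_{s,2s}$-minor and no $\mathrm{PG}(m-1,q')$-minor with $q'>q$, then $E(M)$ is covered by $q^{r(M)+\eta}$ sets of rank less than $s$.

**(R5)** [2]. Given $q$, $w$ and $\varepsilon>0$, for large $n$ every subset of $\mathrm{PG}(n-1,q)$ of density at least $\varepsilon$ contains an $\mathrm{AG}(w-1,q)$.

**(R6)** [15; 14, Lemma 3.1]. Cliques are uniquely representable over every field. If $n\ge3$ and $\mathrm{PG}(n-1,q)$ is represented over $F$, then $F\supseteq\mathrm{GF}(q)$ and the representation is equivalent to a $\mathrm{GF}(q)$-matrix.

### The setting

Throughout, $N=M/C_0\backslash D_0$ is isomorphic to $M(K_{n+1})$ or $\mathrm{PG}(n-1,q)$, with $C_0$ independent and $D_0$ coindependent. Put $Q=V/V_{C_0}$, and use a bar for images in $Q$.

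A *subgeometry* of $N$ is a complete subgraph or a flat, respectively. We use three elementary facts.

- Every partition of $E(N)$ into two parts has a spanning part.
- Every cocircuit of $N$ has at least $n$ elements.
- Every subspace of $Q$ has a complement spanned by a subgeometry. For a clique, choose the complement from the edges at one vertex.

Call $S\subseteq E$ *small* if $S\cap E(N)$ does not span $N$. If $\lambda(S)<n$, then exactly one of $S$ and $E-S$ is small. Since $\lambda$ is minor-monotone,
$$\dim\overline{V_S}\le\lambda(S)\quad\text{for every small }S.\tag{1}$$
Hence the small sets with $\lambda<n/3$ form a tangle. By [3], the function
$$\kappa(Z)=\min\big(\{\lceil n/3\rceil\}\cup\{\lambda(S):S\supseteq Z,\ S\text{ small}\}\big)$$
is a matroid rank function.

We assume connectivity only where we say so, in one of two forms.

- **(A)** $M$ is vertically $k$-connected.
- **(B)** $F$ is finite, $N$ is a clique, and $M^*$ is simple and vertically $k$-connected.

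Note that $N$ itself satisfies (A) for every $k$.

**Lemma 4.** *Let $S$ be small, with $b=\lambda(S)\le\min(k,n)-2$. Under (A), $E-S$ is spanning and $r(S)=b$. Under (B), $S$ is independent and $|S|\le|F|^b$.*

*Proof.* By (1), $S$ is not spanning. This gives the first claim.

Assume (B). If $S$ spanned $M^*$, then $r^*(E-S)=b$, and so $\binom n2=r^*(N)\le b+\binom{b+1}2$. This is false. Hence $E-S$ spans $M^*$, so $S$ is independent and $r^*(S)=b$. ∎

**Lemma 5.** *Assume (A), with $\min(k,n)\ge3c+2$. If $\operatorname{dist}(A,AD)\le2c$, then $D$ is constant outside a set of rank at most $c$.*

*Proof.* The vectors $(a_e,D_ea_e)$ span a space $Z$ of dimension at most $r+c$. The corresponding space for $N$ has dimension at most $n+c$.

A triangle of $N$ on which $D$ is not constant contributes a nonzero vector $(0,v)$ to the latter space, with $v$ in the span of the triangle. So a maximal family of such triangles with independent spans has at most $c$ members.

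Take a subgeometry complementary to their total span. Then $D$ is constant on each of its triangles, and so has one value $\theta$ on the whole subgeometry, which has rank at least $n-2c>c$.

Let $S=\{e:D_e=\theta\}$. On $Z$, the map $(v,v')\mapsto v'-\theta v$ has image $V_{E-S}$ and kernel of dimension at least $r(S)$. Hence $\lambda(S)\le c$. By (1), $S$ is not small. So $E-S$ is small, and Lemma 4 applies. ∎

## 3. Certificates

Let $A$ and $A'$ represent $M$ in $V$ and $V'$. Assume that they *agree on $N$*: the spaces $V/V_{C_0}$ and $V'/V'_{C_0}$ are both identified with $Q$, in such a way that $\bar a_e=\bar a'_e$ for $e\in E(N)$.

Put $W=V\oplus V'$ and $W_S=V_S\oplus V'_S$. The *width* of a subspace $X\le W$ is
$$\dim\{v\in Q:(v,v)\in\bar X\}.$$

A *certificate* is a subspace $X\le W$ together with a partition of $E$ into blocks. For each block $B$, put $\rho_B=\dim(W_B+X)/X$ and $h_B=\lfloor\rho_B/2\rfloor$. The *cost* of the certificate is
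$$\dim X+\sum_Bh_B-r.$$

For $g\le W$, a *$g$-matching* is an independent set $C$ with $W_C\cap g=0$. Put
$$\mu(g)=\max\{|C|:C\text{ a $g$-matching}\}+\dim g-r.$$
By (R2) in $W/g$, the number $\mu(g)$ is the least cost of a certificate with $X\supseteq g$.

**Lemma 6.**

1. *If $C$ is a maximum $g$-matching and a certificate $X\supseteq g$ has cost $\mu(g)$, then $X\subseteq g+W_C$.*
2. *If $C$ is a $g$-matching and some $g$-matching has size $j\ge|C|$, then some $g$-matching $C'$ of size $j$ satisfies $W_C\subseteq g+W_{C'}$.*
3. *A certificate for $M$ induces one for $N$ with the same width and no larger cost.*
4. *For $e\in C_0$, a certificate for $M/e$ lifts to one for $M$ that contains $W_e$, has the same width, and costs one more.*

*Proof.* (1) Put $x_B=\dim(W_{C\cap B}\cap X)$. Then $2|C\cap B|\le\rho_B+x_B$, so $|C\cap B|\le h_B+x_B$. Also $\sum x_B\le\dim\big(X\cap(g+W_C)\big)-\dim g$. Since $|C|=\sum h_B+\dim X-\dim g$, the claim follows.

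(2) Choose $C'$ of size $j$ with $|C\cap C'|$ maximum. Suppose that $e\in C$ and $W_e\not\subseteq g+W_{C'}$. Modulo $g$, the vectors $a_f,a'_f$ with $f\in C'+e$ satisfy at most one linear relation, up to scalars. Any such relation involves some $f\in C'-C$. If there is no relation, take any $f\in C'-C$. Then $C'-f+e$ is a better choice than $C'$, a contradiction.

(3) Contract a nonloop $e$ lying in block $B$, and take the image of $X$. The rank drops by one. Either $\dim X$ drops, or $W_e\cap X=0$ and $\rho_B$ drops by two. So the cost does not increase. Deleting $D_0$ does not increase it either.

(4) Take the preimage of $X$, and make $\{e\}$ a new block. ∎

Fix an integer $T\ge1$. Call a subspace or certificate *wide* if its width is at least $100T$.

**Lemma 7.** *Assume (A) or (B), with $k\ge100T$, and let $X$ be a wide certificate of cost at most $T$. Then, for some $D$, the distance $\operatorname{dist}(A,A'D)$ is bounded in terms of $T$ (and $|F|$, under (B)). Under (A), moreover:*

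- *$X$ and the vectors $(a_e,D_ea'_e)$ together span a space of dimension at most $r+27T$;*
- *every block has rank at most 1 modulo one fixed subspace of $V$ of dimension at most $10T$.*

*Proof.* Regard $V$ and $V'$ as subspaces of $W$. Let $X_0=X\cap V$, and let $\pi'$ be the projection onto $V'$. For each block put
$$\sigma_B=\dim(V_B+X)/X,\qquad\alpha_B=\sigma_B-h_B,\qquad\beta_B=\rho_B-\sigma_B-h_B.$$
Then $\alpha_B+\beta_B\in\{0,1\}$.

Let $P$ be a set of blocks with union $S$, and put $\gamma(P)=\sum_{B\in P}\alpha_B+\sum_{B\notin P}\beta_B$. We have
$$\dim(X_0+V_S)+\dim\pi'X=\dim(X+V_S)\le\dim X+\sum_{B\in P}\sigma_B$$
and
$$\dim(\pi'X+V'_{E-S})\le\dim\pi'X+\sum_{B\notin P}(\rho_B-\sigma_B).\tag{2}$$
Add these inequalities and subtract $r(S)+r(E-S)=r+\lambda(S)$. This gives
$$\lambda(S)+\dim\frac{X_0+V_S}{V_S}+\dim\frac{\pi'X+V'_{E-S}}{V'_{E-S}}\le T+\gamma(P).\tag{3}$$
If $E-S$ is small, then (1) and (3) bound the width of $X$ by $T+\gamma(P)$. So $S$ is small whenever $T+\gamma(P)<100T$.

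Call $B$ *neutral* if $(\alpha_B,\beta_B)=(1,0)$. Let $P_0=\{B:\alpha_B\le0\}$. Every term of $\gamma(P_0)$ is nonpositive, so (3) gives $\sum_{B\notin P_0}|\beta_B|\le T$. A non-neutral block outside $P_0$ has $\beta_B\le-1$ and $\alpha_B\le2|\beta_B|$. Hence the set $P_1$ of all non-neutral blocks has $\gamma(P_1)\le2T$.

Let $S_1$ be the union of $P_1$. Adding $j$ neutral blocks to $P_1$ raises $\gamma$ by $j$. Define $X'_0$, $\sigma'_B$ and $S'_1$ in the same way, with $A$ and $A'$ exchanged.

*Case (A).* By (3) and Lemma 4, each of $r(S_1)$, $r(S'_1)$, $\dim X_0$ and $\dim X'_0$ is at most $3T$.

At most $T$ neutral blocks have $h_B\ge1$. Otherwise, form $P$ by adding $T+1$ of them to $P_1$. Then $E-S$ is spanning, and (2) gives $r\le\dim X+\sum_{B\notin P}h_B\le r-1$.

Let $J$ be the union of these blocks with $S_1$ and $S_1'$. Then $r(J)\le7T$. Every other block has $\rho_B=\sigma_B=1$. So every block has rank at most 1 modulo $X_0+V_J$.

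For $e\notin J$, the space $X$ contains some $(\xi a_e,\xi'a'_e)$ with $(\xi,\xi')\ne(0,0)$. If $\xi\xi'\ne0$, put $D_e=\xi'/\xi$. Otherwise $a_e\in X_0$ or $a'_e\in X'_0$. These latter elements, together with $J$, form a set $J^+$ of rank at most $13T$. Put $D=1$ on $J^+$.

Now $X+W_{J^+}$ contains every $(a_e,D_ea'_e)$ and has dimension at most $r+27T$. In particular, $\operatorname{dist}(A,A'D)\le54T$.

*Case (B).* A neutral block with $\sigma_B<|B|$ supports a nonzero vector $x$ with $Ax\in X_0$. Suppose there are $3T+1$ such blocks. By (3) for $P_1$, a nontrivial combination of their vectors maps into $V_{S_1}$. The union of these blocks with $S_1$ is then dependent, contrary to (3) and Lemma 4.

So the union $J$ of all such blocks with $S_1$ and $S'_1$ has bounded size. Every other block has $\sigma_B=\sigma'_B=|B|$ and $\rho_B=2|B|-1$. For such a block, the space
$$\{(x,x')\in F^B\oplus F^B:(Ax,A'x')\in X\}$$
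is spanned by one pair $(u_B,u'_B)$, with both entries nonzero.

Let $\Sigma$ consist of the linear combinations $(x,x')$ of these pairs that satisfy $Ax=0$ and $A'x'=0$. If there are $b$ blocks outside $J$, the cost bound gives
$$\dim\Sigma\ge b-\dim X\ge|E|-r-|J|-T.$$
So $\Sigma$ embeds with bounded codimension in each of the two cycle spaces.

The elements at which $x$, or $x'$, vanishes throughout $\Sigma$ therefore have bounded rank in $M^*$, and so are bounded in number. Put $D_e=1$ on these exceptional elements, and $D_e=u'_B(e)/u_B(e)$ for every other $e\in B$. On a subspace of $\Sigma$ of bounded codimension, both $x$ and $x'$ vanish on all exceptional elements. There $x$ is a cycle of both $A$ and $A'D$. So the two cycle spaces are at bounded distance, and hence so are the row spaces. ∎

## 4. Contracting while keeping two representations apart

This section makes no connectivity assumption.

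**Lemma 8.** *If $X$ is a wide certificate of cost at most $T$, then there is a subspace $Y\le Q$ of dimension at most $37T$ such that:*

- *$v-v'\in Y$ for all $(v,v')\in\bar X$;*
- *for each block $B$, the set $B\cap E(N)$ has rank at most 1 modulo $Y$.*

*Proof.* Pass to $N$ by Lemma 6(3), and apply Lemma 7 there. By Lemma 5, the resulting $D$ has a constant value $\theta$ on a spanning subset of $N$. Hence $\bar X+\{(v,\theta v):v\in Q\}$ has dimension at most $n+27T$.

It follows that $\{v'-\theta v:(v,v')\in\bar X\}$ has dimension at most $27T$. Since $X$ is wide, $\theta=1$. Add to this space the subspace of dimension at most $10T$ from Lemma 7. ∎

**Lemma 9.** *Let $X_1,\dots,X_j$ be wide certificates of cost at most $T$. If $n$ is large in terms of $j$ and $T$, then $X_1\cap\dots\cap X_j$ is wide.*

*Proof.* Let $Y$ be the sum of the subspaces given by Lemma 8. Let $N'$ be a subgeometry complementary to $Y$. Each block of each certificate contains at most one element of $N'$.

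Put $E'=C_0\cup E(N')$, and let $\Sigma$ be the cycle space of $N'$. Then $\dim\Sigma=|E'|-r+\dim Y$. Each $z\in\Sigma$ extends uniquely to cycles $x(z)$ of $A$ and $x'(z)$ of $A'$ supported on $E'$. All cycles supported on $E'$ arise in this way.

Fix one of the certificates, $X$. For each block $B$, let $\Omega_B$ be the space of pairs $(x,x')$ supported on $B\cap E'$ with $(Ax,A'x')\in X$. Put $d_B=\dim\Omega_B$. Then $d_B\ge2|B\cap E'|-\rho_B$, so $\lceil d_B/2\rceil\ge|B\cap E'|-h_B$.

Put $T'=T+\dim Y$. The kernel of the natural map $\bigoplus\Omega_B\to X$ has dimension at least
$$\sum d_B-\dim X\ \ge\ \dim\Sigma-T'+\sum\lfloor d_B/2\rfloor.$$

An element of this kernel has the form $(x(z),x'(z'))$. For $e\in E(N')$, the block containing $e$ shows that $(z_e\bar a_e,z'_e\bar a_e)\in\bar X$. Then $(z_e-z'_e)\bar a_e\in Y$, so $z_e=z'_e$.

The kernel is thus identified with a subspace of $\Sigma$. Its codimension is at most $T'$, and $\sum\lfloor d_B/2\rfloor\le T'$. At most $3T'$ further linear conditions make the component in $\Omega_B$ vanish whenever $d_B\ge2$.

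Do this for all $j$ certificates. We obtain $\Sigma_0\le\Sigma$, of codimension $c\le4jT'$, with the following property. For every block $B$ of every certificate, the restrictions to $B$ of the pairs $(x(z),x'(z))$, $z\in\Sigma_0$, lie in $\Omega_B$ and span a space of dimension at most 1.

For $f\in E'$, let $\Lambda_f\le\Sigma_0^*$ be spanned by the functionals $z\mapsto x(z)_f$ and $z\mapsto x'(z)_f$. Each $\Lambda_f$ has dimension at most 1, and within any block all nonzero $\Lambda_f$ coincide.

Call $e\in E(N')$ *good* if $\Lambda_e\ne0$ and no other $f\in E(N')$ has $\Lambda_f=\Lambda_e$. For good $e$, choose $z\in\Sigma_0$ with $z_e=1$, and consider
$$\sum_{f:\ \Lambda_f=\Lambda_e}\big(x(z)_fa_f,\ x'(z)_fa'_f\big).$$
For each certificate, this is a sum of contributions of whole blocks. So it lies in every $X_i$. Its image in $Q\oplus Q$ is $(\bar a_e,\bar a_e)$.

It remains to show that the good elements span $N'$. Suppose more than $3c$ elements are not good. Then $\Sigma_0^\perp\le F^{E(N')}$ contains $c+1$ nonzero vectors with disjoint supports of size at most 2. Some nonzero combination of them lies in $\Sigma^\perp$, which is the row space of $N'$. So $N'$ has a cocircuit of size at most $2c+2$, which is impossible for large $n$.

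Hence at most $3c$ elements are not good, and for large $n$ the rest span $N'$. The intersection therefore has width at least $n-37jT$. ∎

Call $(A,A')$ *separated* if $\mu(g)\ge T$ for every wide $g$. Equivalently, every wide certificate costs at least $T$.

**Proposition 10.** *Suppose we are given $\ell$ separated pairs of representations of $M$, and that $n$ is large in terms of $\ell$ and $T$. Then there is $C\subseteq C_0$ such that, in $M/C$, all the pairs are still separated and $C_0-C$ lies in a small set $S$ with $\lambda_{M/C}(S)\le2\ell T$.*

*Proof.* Contract a maximal subset of $C_0$ that keeps all pairs separated, and rename the result $M$. Each remaining $e\in C_0$ is *critical* for some pair, meaning that this pair is not separated in $M/e$.

Since $\kappa$ is a matroid rank function, it suffices to prove the following. If $Z$ is a nonempty set of at most $2T+1$ elements, all critical for one pair $(A,A')$, then $\kappa(Z)\le2T$.

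For $e\in Z$, Lemma 6(4) gives a wide certificate $X_e\supseteq W_e$ of cost at most $T$. By Lemma 9, there is a subspace $g\le\bigcap X_e$ of dimension $100T$ that maps injectively into the diagonal of $Q\oplus Q$. Since the pair is separated, $\mu(g)=T$ and each $X_e$ has cost $T$. The projection of $g$ to $V$ is injective. Call its image $L$.

Let $C$ be any independent set with $V_C\oplus L=V$. Then $C$ is a $g$-matching of size $r-\dim g$, and $(g+W_C)\cap V'=V'_C$. By Lemma 6(2), there is a maximum $g$-matching $C'$ such that $g+W_{C'}$ contains $g+W_C$. The codimension is $2T$. By Lemma 6(1), $g+W_{C'}$ also contains $W_Z$. Therefore
$$r(C\cup Z)-r(C)\le2T.\tag{4}$$

Adjoin a basis of $L$ to $A$, and apply (R1) to this basis and $Z$. Extend the resulting set to an independent set $C\subseteq E$ with $V_C\oplus L=V$. Since $L$ embeds in $V/V_C$, inequality (4) shows that the minimum in (R1) is at most $2T$. So there is a set $S$ with $Z\subseteq S\subseteq E$ and
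$$\lambda(S)+\dim(V_{E-S}+L)/V_{E-S}\le2T.$$
As $\dim\bar L=100T$, (1) shows that $E-S$ is not small. So $S$ is small, and $\kappa(Z)\le2T$. ∎

## 5. Confinement

**Proposition 11.** *Given $s,m,q$, there is $t$ such that the following holds for all large $k$ and $n$. Let $M$ be as in Theorem 2, with $N\cong\mathrm{PG}(n-1,q)$. If two representations $A,A'$ of $M$ over any field agree on $N$, then $\operatorname{dist}(A,A'D)\le t$ for some $D$.*

*Proof.* Put $T=\eta+4s$, with $\eta$ from (R4), and put $w=100T$. By Lemma 7, it suffices to show that the pair is not separated.

Suppose it is separated. After contracting as in Proposition 10, we may assume that $C_0$ lies in a small set $S$ with $\lambda(S)\le2T$.

The set $E_1=E(N)-S$ omits at most $q^{2T}$ points of $N$. The kernel of $V_{E_1}\to Q$ lies in $V_S\cap V_{E-S}$, so $r_M(E_1)\le n+2T$.

Choose a basis $I\subseteq E_1$ of $N$, and apply (R4) to $(M|E_1)/I$. We obtain a set $E_2$ with
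$$I\subseteq E_2\subseteq E_1,\qquad|E_2|\ge q^{-2T-\eta}|E_1|,\qquad r_M(E_2)\le n+s-1.$$
By (R5), $E_2$ contains a set $R$ with $N|R\cong\mathrm{AG}(w-1,q)$.

Let $g$ be the span of the vectors $(a_e,a'_e)$ with $e\in R$. It has width $w$. The kernels of $V_R\to Q$ and $V'_R\to Q$ have dimension at most $s-1$, so $\dim g\le w+2s-2$. Since $\mu(g)\ge T$, there is a $g$-matching $C$, necessarily disjoint from $R$, with
$$r(M/C)\le w+2s-2-T.$$

Since $g$ embeds in $W/W_C$, every $P\subseteq R$ satisfies $r_N(P)\le2r_{M/C}(P)$. So a set of rank less than $s$ in $M/C$ contains at most $q^{2s-2}$ of the $q^{w-1}$ elements of $R$. Now (R4) gives
$$w-1-(2s-2)\le w+2s-2-T+\eta.$$
This contradicts the choice of $T$. ∎

The next lemma is a finite-window version of known results on almost invariant subspaces; compare [11].

**Lemma 12.** *Let $\sigma$ be a semilinear bijection of a finite-dimensional space, and put $\ell=3(12t+1)$. If $\operatorname{dist}(U,\sigma^iU)\le t$ for $1\le i\le\ell$, then $U$ is within distance $6t$ of a $\sigma$-invariant subspace.*

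*Proof.* For each integer $\theta\in[\ell/3,2\ell/3]$, the function
$$\Phi_\theta(Y)=\sum_{i=1}^{\ell}\dim(Y+\sigma^iU)-\theta\dim Y$$
is submodular on subspaces. So it has a largest minimiser $Y_\theta$.

Put $\alpha=\dim(Y_\theta+U)/U$ and $\beta=\dim(Y_\theta+U)/Y_\theta$. Then
$$0\ge\Phi_\theta(Y_\theta)-\Phi_\theta(U)\ge\ell(\alpha-2t)-\theta(\alpha-\beta).$$
Hence $\operatorname{dist}(U,Y_\theta)=\alpha+\beta\le6t$.

Suppose $Y$ minimises a function $\Psi$ for which $\Phi_{\theta+1}-\Psi$ is nonincreasing. Writing $Y'=Y_{\theta+1}$, we have
$$\Phi_{\theta+1}(Y+Y')-\Phi_{\theta+1}(Y')\le\Phi_{\theta+1}(Y)-\Phi_{\theta+1}(Y\cap Y')\le\Psi(Y)-\Psi(Y\cap Y')\le0.$$
So $Y\subseteq Y_{\theta+1}$.

This applies to $Y_\theta$, with $\Psi=\Phi_\theta$. It also applies to $\sigma Y_\theta$, where $\Psi$ is $\Phi_\theta$ with its sum taken over $2\le i\le\ell+1$. Thus $Y_\theta+\sigma Y_\theta\subseteq Y_{\theta+1}$.

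There are $12t+2$ values of $\theta$ and only $12t+1$ possible dimensions. So $Y_\theta=Y_{\theta+1}$ for some $\theta$, and this subspace is invariant. ∎

**Proof of Theorem 2.** Let $t$ be as in Proposition 11. All bounds below depend only on $t$, and we take $k$ and $n$ large compared with them.

By (R6), we may scale $A$ so that its minor $N$ is defined over $\mathrm{GF}(q)$. Let $\sigma$ raise coordinates to the $q$th power. Each $\sigma^iA$ represents $M$ and agrees with $A$ on $N$.

*Step 1: scaling over the algebraic closure.* Proposition 11 gives $D^{(1)}\in(F^\times)^E$ with $\operatorname{dist}(A,(\sigma A)D^{(1)})\le t$. Choose $D$ over $\bar F$ with $D_e^{q-1}=D^{(1)}_e$, and put $U=U(AD)\le\bar F^E$. Then $\operatorname{dist}(U,\sigma U)\le t$, and hence $\operatorname{dist}(U,\sigma^iU)\le it$.

For each $i\le3(12t+1)$, Proposition 11 also gives a scaling $\Delta_i$ with $\operatorname{dist}(U,(\sigma^iU)\Delta_i)\le t$. By the triangle inequality and Lemma 5, $\Delta_i$ is constant outside a set $Z_i$ of bounded rank.

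Let $U'$ consist of the vectors in $U$ that vanish on $\bigcup Z_i$. It has bounded codimension in $U$, and $\operatorname{dist}(U',\sigma^iU')\le t$ for all these $i$. By Lemma 12, $U$ is within a bounded distance $t_1$ of a $\sigma$-invariant subspace $U_0$. The reduced echelon basis of $U_0$ is fixed by $\sigma$, so $U_0$ is defined over $\mathrm{GF}(q)$.

*Step 2: scaling over $F$.* Since $F$ contains the $(q-1)$th roots of unity, the $D_e$ generate a finite Galois extension of $F$. For each $e$, the map $\chi_e(\tau)=\tau(D_e)/D_e$ is a character of its Galois group.

Each $\tau$ fixes $U_0$, so $\operatorname{dist}(AD,A\,\tau(D))\le2t_1$. By Lemma 5, $\chi_e(\tau)$ takes a single value $\chi(\tau)$ outside a set of rank at most $t_1$. Three such sets cannot cover $E$, so $\chi$ is a character.

Let $Z=\{e:\chi_e\ne\chi\}$. Distinct characters differ on at least half the group. Averaging over a basis of $Z$ therefore gives $r(Z)\le2t_1$.

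Fix $f\notin Z$. Put $D^\circ_e=D_e/D_f$ for $e\notin Z$, and $D^\circ_e=1$ for $e\in Z$. Then $D^\circ$ has entries in $F$. The spaces $U(AD^\circ)$ and $U$ contain the same vectors vanishing on $Z$, so they are within distance $4t_1$. Hence $A$ is $5t_1$-close to $\mathrm{GF}(q)$. ∎

**Proof of Corollary 3.** In part 1, let $\mathcal Q$ be the finite set of prime powers over which $U_{s,2s}$ is not representable, and put $m=s$. In part 2, let $\mathcal Q$ be the set of orders of proper subfields, put $s=|F|$, and assume $m\ge3$. In either case $M$ has no $U_{s,2s}$-minor and no $\mathrm{PG}(m-1,q)$-minor with $q\notin\mathcal Q$.

List $\mathcal Q$ as $q_1>\dots>q_l$, and put $n_0=m$. Choose $n_i\ge n_{i-1}$ large enough for Theorem 2 with parameters $(s,n_{i-1},q_i)$. Take $n=n_l$, and take the largest of the associated values of $k$ and of $t$. Apply Theorem 2 for the least $i$ such that $M$ has a $\mathrm{PG}(n_i-1,q_i)$-minor. ∎

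## 6. Inequivalent representations

From now on, $F$ is finite of order $q$ and characteristic $p$, and $N$ is a clique.

### Lemmas on cliques

**Lemma 13.** *There is $c_0=c_0(F)$ such that every matroid with a spanning clique restriction has at most $c_0$ inequivalent $F$-representations.*

*Proof.* Normalise each representation so that the clique consists of the unit vectors and their differences. For any set of rows, the vectors whose entries in those rows sum to zero are spanned by clique elements. So whether such a sum vanishes in a given column does not depend on the representation.

If column $e$ is nonzero in distinct rows $i$ and $j$, consider the function $A\mapsto A_{je}/A_{ie}$ on normalised representations. These *ratio functions* determine $A$ up to equivalence. So it suffices to bound the number of distinct ones.

Suppose there are very many, and fix a representation $A^0$. By Ramsey's theorem, we can find triples $(e_u,i_u,j_u)$ with distinct ratio functions, for $1\le u\le p(q-1)+1$, such that:

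- the $i_u$ are all equal or all distinct, and likewise the $j_u$;
- the sets $I=\{i_u\}$ and $J=\{j_u\}$ are disjoint;
- for $u\ne v$, the entries $A^0_{i_ve_u}$ and $A^0_{j_ve_u}$ depend only on whether $v<u$.

Let $u\equiv1\pmod p$. The numbers of indices before and after $u$ are both multiples of $p$. So in $A^0$, the entries of column $e_u$ sum to zero over $I-\{i_u\}$, and also over $J-\{j_u\}$. The same then holds in every representation.

The map $x\mapsto(\sum_Ix_i,\sum_Jx_j)$ is contraction by a fixed set of clique elements. It sends each such $e_u$ to $(A_{i_ue_u},A_{j_ue_u})$. There are $q$ such indices $u$, so two of them have the same nonzero ratio in $A^0$. These two have parallel images in the contraction, and so have the same ratio in every representation. This is a contradiction. ∎

**Lemma 14.** *Let a clique $K$ span a space $L$ with $\dim L\ge3c+2$. Let $Y_1,Y_2\le L$ have dimension at most $c$. The image of $K$ in $L/Y_1$ has a spanning clique restriction. If an isomorphism $L/Y_1\to L/Y_2$ sends each element of $K$ to a nonzero scalar multiple of itself, then $Y_1=Y_2$ and the isomorphism is scalar.*

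*Proof.* For the first claim, take a subgeometry complementary to $Y_1$. For the second, the multipliers $D$ satisfy $\operatorname{dist}(K,KD)\le2c$. By Lemma 5 they are constant on a spanning subset of $K$. ∎

**Lemma 15.**

1. *Suppose $C_0$ lies in a small set $S$ with $\lambda(S)\le b$, and $n$ is large in terms of $b,h,q$. Then $E(N)-S$ contains the edge set $R$ of a $K_{h,h}$ such that $V_R\to Q$ is injective.*
2. *Let $R\cong M(K_{h,h})$ be represented, with $h$ even, and let $Y$ be a subspace of dimension less than $h/2$. Then $R$ has a forest, skew to $Y$, whose contraction simplifies to $M(K_{h/2})$.*

*Proof.* (1) The surjection $V_{E-S}\to Q$ has a kernel $H$ of dimension at most $b$. Choose a linear section $\psi$. Scale the edges $ij$ of $N$, for $i<j$, so that $\bar a_{ij}=u_i-u_j$.

Discard the at most $2b$ vertices incident with edges in $S$. Colour each remaining edge by $a_{ij}-\psi(u_i-u_j)\in H$. By Ramsey's theorem, some $2h$ vertices have all their edges of one colour $y$. Let $R$ join the first $h$ of them to the last $h$. Its vectors are $(\psi u_i+y)-\psi u_j$, so $r_M(R)\le2h-1=r_N(R)$.

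(2) Contract edges one at a time. First contract a matching of size $h/2$. Then contract one edge from each unmatched vertex to a matched vertex. At each step the available edges have rank at least $h/2$, so one of them lies outside the current image of $Y$. ∎

The next lemma is the clique version of the linking lemma in [14, §7].

**Lemma 16.** *Let $J$ be small, with $\lambda(J)=\kappa(J)=b$, and put $G=V_J\cap V_{E-J}$. Suppose $n$ is large in terms of $b,n',q$. Then there is $C\subseteq E-J$, skew to $J$, such that $M/C$ has a clique restriction outside $J$, of rank at least $n'$, whose span meets $V_J$ exactly in $G$.*

*Proof.* Contract a maximal subset of $C_0-J$ that keeps $\kappa(J)=b$. Contracting any remaining $e\in C_0-J$ lowers $\kappa(J)$, so $\kappa(J+e)=b$. Hence $J$ and the rest of $C_0$ lie in a small set with $\lambda=b$.

Take $R$ from Lemma 15(1), with $h$ large and even. Every set containing $J$ and disjoint from $R$ has $\lambda\ge b$. Otherwise, neither it nor its complement could be small.

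Apply (R1) to $J$ and $R$, and then apply Lemma 15(2) with $Y$ the intersection of their spans. The span of the resulting clique meets the span of $J$ in dimension $b$.

Since the connectivity of $J$ has not dropped, the whole contracted set is skew to $J$. The intersection is contained in $G$, and so equals $G$. ∎

### Counting representations

Put $d(A,A')=\min_D\operatorname{dist}(A,A'D)$.

**Proposition 17.** *There is $t=t(F)$ such that, under (A) or (B) with $k$ and $n$ large, $M$ does not have $c_0+1$ representations with all pairwise values of $d$ greater than $t$.*

*Proof.* Put $s=c_0+1$, $\ell=\binom s2$ and $T=5^\ell$. Let $t$ be the bound in Lemma 7. Suppose that $A^1,\dots,A^s$ are such representations, in spaces $V^1,\dots,V^s$.

By (R6), we may assume that they all agree on $N$. By Lemma 7, every pair is separated. Contract as in Proposition 10, and take $R$ from Lemma 15(1), with $h$ large and even. In every representation, the span of $R$ maps isomorphically onto the same subspace $L\le Q$. We identify these spans with $L$.

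For an independent set $C$ with $C\cup R$ spanning, put $L^i_C=V^i_C\cap L$. Its dimension does not depend on $i$. We will find $C$ for which these $s$ subspaces are distinct and have dimension at most $2T$.

Start with $C$ a basis of $M/R$, so that every $L^i_C$ is zero. Treat the pairs $(i,j)$ in turn, with parameters $m=5^\ell,5^{\ell-1},\dots,5$.

For the current pair, choose a common complement $L'$ of $L^i_C$ and $L^j_C$ in $L$. Two subspaces of equal dimension always have one. The subspace
$$g=\{(v,v):v\in L'\}\le V^i\oplus V^j$$
is wide, and $C$ is a $g$-matching of size $r-\dim g$. By Lemma 6(2), there is a $g$-matching $C'$ of size $|C|+m$ with $W_C\subseteq g+W_{C'}$.

Projecting gives $V^i_{C'}+L'=V^i$, and likewise for $j$. So $V^i_{C'}\cap L'$ and $V^j_{C'}\cap L'$ both have dimension $m$. They meet trivially, because $C'$ is a $g$-matching. Hence
$$\operatorname{dist}(L^i_{C'},L^j_{C'})\ge2m.$$

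The containment $W_C\subseteq g+W_{C'}$ also gives $V^i_C\subseteq V^i_{C'}+(V^j_{C'}\cap L')$. So $r(C\cup C')\le|C|+2m$. In every representation, the spans of $C$ and $C'$ are therefore within distance $3m$. Thus the distance for any other pair changes by at most $6m$.

Replace $C$ by $C'$, which raises each $\dim L_C^i$ by $m$, and continue. Since $6(m/5+m/25+\cdots)<2m$, the final subspaces $L^i_C$ are distinct.

Apply Lemma 15(2) with $Y=\sum_iL^i_C$, and contract both $C$ and the resulting forest. We obtain $s$ representations of one matroid, namely a large clique modulo $s$ distinct subspaces of dimension at most $2T$. By Lemma 14, they are inequivalent and the matroid has a spanning clique. This contradicts Lemma 13. ∎

**Proposition 18.** *There is $c_1=c_1(F)$ such that the following holds for every $t$. Assume (A) or (B), with $k$ and $n$ large in terms of $t$ and $F$. Then, for each representation $A$ of $M$, at most $c_1$ inequivalent representations $A'$ satisfy $d(A,A')\le t$.*

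*Proof.* Put $c_1=c_0^2\,q^{c_0q^{c_0}}$. Suppose that $A_1,\dots,A_{c_1+1}$ are inequivalent, and scale them so that their pairwise distances are at most $2t$.

*Stacking.* Let $A^+$, spanning $V^+$, have row space $\sum_iU(A_i)$. Each $A_i$ is the image of $A^+$ modulo a subspace $Y_i$ of bounded dimension. Adjoin a set $Z$ of new elements consisting of a basis of each $Y_i$. The resulting matroid $M^+$ has $M$, and hence $N$, as a minor.

Choose a small set $J^+\supseteq Z$ in $M^+$ with $\lambda(J^+)$ minimum. This minimum is at most $|Z|$. Put $J=J^+-Z$. Then $J$ is small in $M$, and $\lambda_M(J)\le|Z|$.

Apply Lemma 16 to $J^+$ in $M^+$. We obtain a set $C\subseteq E-J$ and a large clique $K$ in $M^+/C$. The span $L$ of $K$ meets $V^+_{J^+}$ exactly in $G=V^+_{J^+}\cap V^+_{E-J}$. Put
$$M'=(M/C)|(J\cup K),\qquad\Gamma_i=\{(x,v)\in F^J\oplus G:A^+x+v\in Y_i\}.$$

A vector $x\in F^E$ is a cycle of $A_i$ exactly when $\big(x|_J,\ A^+(x|_{E-J})\big)\in\Gamma_i$. Hence:

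$(*)$ No two of the $\Gamma_i$ differ only by a scaling of the coordinates in $J$.

In the representation of $M'$ induced by $A_i$, the space $\Gamma_i$ is also the space of linear relations between $J$ and $L$. By Lemma 14, an equivalence between two of these representations is scalar on the span of $K$. So $(*)$ shows that they are pairwise inequivalent.

*Case (A).* By Lemma 4, $E-J$ spans $M$. So $a^+_e\in Y_1+G$ for each $e\in J$, and $K$ spans $M'$. By Lemma 14, $M'$ has a spanning clique. This contradicts Lemma 13.

*Case (B).* By Lemma 4, $J$ is independent in $M$. So $\Gamma_i$ projects injectively onto a subspace $G_i\le G$, and is the graph of a family of functionals $(\xi^i_e)_{e\in J}$ on $G_i$. These functionals represent the simple matroid $M^*|J$.

The matroid $M'/J$ is represented by $K$ modulo $G_i$. By Lemmas 13 and 14, there are at most $c_0$ distinct subspaces $G_i$. We keep more than $c_1/c_0$ indices that have the same $G_i$.

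For $I\subseteq J$, call $(\langle\xi^i_e\rangle)_{e\in I}$ the *pattern* of $i$ on $I$. By $(*)$, distinct indices have distinct patterns on $J$.

If $I$ is a basis of $M^*|J$, then $K$ is a spanning clique of $M'/(J-I)$. By Lemma 14, distinct patterns on $I$ give inequivalent representations of this minor. So every independent set of $M^*|J$ carries at most $c_0$ patterns.

Now let $I$ be independent in $M^*|J$, with $|I|=j<c_0$. Its closure has at most $q^j$ elements. Once the pattern on $I$ is fixed, there are at most $q^j$ choices for each functional in the closure. So the closure carries at most $c_0q^{jq^j}\le c_1/c_0$ patterns.

Two indices therefore agree on the closure, and they differ at some element $e$ outside it. Thus $I+e$ is independent and carries more patterns than $I$. Starting from $I=\varnothing$, after $c_0$ steps we reach an independent set with more than $c_0$ patterns. This is a contradiction. ∎

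**Proof of Theorem 1.** Take $t$ from Proposition 17. Choose $n$, and then $k$, large enough for Propositions 17 and 18 and for (R3) with $K_{n+1}$.

Let $M$ be vertically $k$-connected and $F$-representable. Loops and parallel elements do not affect the number of representations, so assume that $M$ is simple. If $r(M)\le k$, then $|E|\le q^k$ and the number of representations is bounded.

Otherwise, every cocircuit of $M$ has at least $k$ elements. By (R3) applied to $M^*$, either $M$ or $M^*$ has an $M(K_{n+1})$-minor. Dual matroids have the same number of inequivalent representations, so we may assume (A) or (B).

Take a maximal family of representations with all pairwise values of $d$ greater than $t$. By Proposition 17, it has at most $c_0$ members. Every representation is within $t$ of one of them. By Proposition 18, $M$ has at most $c_0c_1$ inequivalent representations. ∎
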